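\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}

\def\D{{\mathbb D}}
\def\C{{\mathbb C}}
\def\B{{\cal B}}
\def\eps{\varepsilon}
\def\dist{{\rm dist}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}

\title{Total Disconnectedness of the Double Points of Planar Brownian Motion}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Guided by an analogy with fractal percolation, we study how easily the
Brownian trace can be disconnected. We prove that the set of double points
of planar Brownian motion is almost surely totally disconnected. This
answers a question from the list of open problems in the book of M\"orters
and Peres. The result follows from a stronger one: there is no continuum
along which two independent Gaussian free fields both stay bounded below.

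We also show that, in dimensions two and three, the Brownian trace becomes
totally disconnected when a suitable set of Hausdorff dimension zero is
removed. Its topological Hausdorff dimension is therefore one, which solves
a problem of Balka, Buczolich and Elekes.
\end{abstract}

\section{Introduction} \label{sec-intro}

The size of a random fractal says little about its connectivity.
Mandelbrot's fractal percolation, for instance, can have Hausdorff dimension
larger than one and still be \emph{totally disconnected}, meaning that all
its connected components are single points. Larger components appear only
when the parameter of the model reaches a critical value \cite{CCD}. For
fractals that come without a parameter, it can be hard to tell on which side
of such a transition they lie.

Here we decide this for the set of double points of planar Brownian motion.
That set has Hausdorff dimension two, and our main result is that it is
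totally disconnected (Theorem~\ref{thm-double}).

The strategy has a parallel in the work of Broman and Camia \cite{BC} on scale
invariant Poisson models. They found that scale invariance produces a
\emph{gap}: if the probability of crossing a shell is below a certain
threshold, it is zero. Combining the gap with one-sided continuity in the
parameter, they concluded that connections cannot fade out gradually at the
critical point.

We give a proof by contradiction, with a dimension in
the role of the crossing probability. Two independent Brownian paths can be
placed inside the sets where two independent Gaussian free fields are bounded
below. A continuum common to both sets has a critical level for the
\emph{sum} of the fields. Near that level connections do fade out gradually:
the continuum must pass through a set of ``gates'' whose dimension can be
made arbitrarily small. At such a gate the \emph{difference} of the fields
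has to stay bounded. This is an independent test, repeated at every scale,
and it has a gap: in a set of small enough dimension, no point passes it.

Section~\ref{sec-main} presents the main theorems, Section~\ref{sec-cut}
deals with cuts of the Brownian trace, and Section~\ref{sec-appl} gives
applications. The proofs are collected in Section~\ref{sec-proofs}.

\subsection{Two Motivating Questions} \label{sec-questions}

The first question appears among the selected open problems at the end of
\cite{MP}: is the set of double points of planar Brownian motion totally
disconnected? In three dimensions the double points are too few to contain a
continuum, but in the plane no argument based on size is available. It is
known that the planar trace contains no line segment \cite{Pem} and that it
has cut points \cite{Bur}. Neither fact excludes an irregular continuum
running through its heavily visited parts.

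The second question grew out of a problem of Werner from the same list. He
asked whether one can travel between any two components of the complement of
the planar trace while meeting the trace in only finitely many points. Balka,
Buczolich and Elekes \cite{BBE} introduced the \emph{topological Hausdorff
dimension}, which measures how large a set must be removed to disconnect a
space completely. They asked for its value for the Brownian trace in
dimensions two and three. To the best of our knowledge, this question and the
one about double points have both remained open.

The closest earlier results concern the Gaussian free field. Aru, Papon and
Powell \cite{APP} proved that its thick points are totally disconnected. We
share with them the idea of using level lines, along which the field is
moderate, as barriers. In our setting the barriers can be crossed, and the
task is to find out where. Aru, Garban and Sep\'ulveda \cite{AGS} showed
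that, for a lattice field with at least two components, the sites where the
field lies in a fixed ball form only small clusters. We need a continuum
statement for an unbounded cone in place of a ball. The link between Brownian
paths and the free field that we use is due to Aru, Lupu and Sep\'ulveda
\cite{ALS1,ALS2}.

\section{Definitions and Main Results} \label{sec-main}

We identify the plane with $\C$, and write $\D$ for the open unit disc and
$B(z,r)$ for an open disc. A \emph{continuum} is a compact connected set with
more than one point. Hausdorff and packing dimension are denoted by $\dim_H$
and $\dim_P$. Recall that $\dim_P S$ is the infimum of those $s$ for which
$S$ is a countable union of sets of upper box dimension at most $s$, and that
$\dim_H S\leq\dim_P S$.

\begin{definition}
A \emph{dust} is a countable union of compact, totally disconnected sets.
\end{definition}
By the sum theorem of dimension theory \cite[Chapter II]{HW}, a nonempty
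dust has topological dimension zero. In particular, it is totally
disconnected.

A \emph{Gaussian free field} (GFF) in an open set $\Omega\subset\D$ is the
centered Gaussian distribution whose covariance is the Dirichlet Green
function $G_\Omega$, normalized by $G_\Omega(x,y)\sim-\log|x-y|$ near the
diagonal. We extend it by zero, so that it is a random element of
$H^{-1}(\C)$.

Fix a smooth, radial function $\rho\geq0$ of integral one, supported in
$\{1/2<|x|<1\}$. For a distribution $h$, let $h_n(z)$ be the result of
testing $h$ against $\rho_{n,z}(x)=4^n\rho(2^n(x-z))$. With
$t^\pm=\max(\pm t,0)$, set
\[
m^\pm(h,z)=\limsup_{N\to\infty}\frac1N\sum_{n=1}^N h_n(z)^\pm,
\qquad
m(h,z)=\limsup_{N\to\infty}\frac1N\sum_{n=1}^N |h_n(z)|.
\]
These quantities are subadditive in $h$ and depend only on the restriction of
$h$ to a neighborhood of $z$. Adding a bounded function $g$ to $h$ changes
them by at most $\|g\|_\infty$.

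\begin{definition}
We say that $h$ is \emph{bounded below at $z$} if $m^-(h,z)<\infty$. The set
of all such $z\in\D$ is denoted by $\B(h)$.
\end{definition}
Note that $\B(h)$ is the increasing union, over $j\geq1$, of the compact sets
\[
\B_j(h)=\Big\{z: |z|\leq1-1/j,\ \sum_{n=1}^N h_n(z)^-\leq jN
\text{ for all } N\geq1\Big\}.
\]

Our two main theorems are the following.

\begin{theorem} \label{thm-double}
Let $W$ be a planar Brownian motion. With probability one, the set
\[
\{z: z=W(s)=W(t)\text{ for some } 0\leq s<t\}
\]
is totally disconnected. So is the intersection of the traces of two
independent planar Brownian motions with any given starting points.
\end{theorem}

\begin{theorem} \label{thm-fields}
Let $\phi$ and $\psi$ be independent GFFs in $\D$, and let $\tau>0$. With
probability one, $\B(\phi+\tau\psi)\cap\B(\phi-\tau\psi)$ is a dust. In
particular, if $h$ and $h'$ are independent GFFs in $\D$, then
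$\B(h)\cap\B(h')$ is almost surely a dust.
\end{theorem}

\noindent{\bf Remark} \, Theorem~\ref{thm-fields} says that the pair
$(\phi,\psi)$ cannot stay close to the cone $\{(x,y):x\geq\tau|y|\}$ along a
continuum. This covers every opening angle less than $\pi$, and it is sharp.
For the half-plane, $\tau=0$, the conclusion fails, because $\B(\phi)$
contains Brownian arcs (Lemma~\ref{lemma-embed}).
\vspace{3mm}

The two main ingredients of the proof are Lemma~\ref{lemma-gates}, which
describes the gates, and Lemma~\ref{lemma-gap}, which provides the gap.

\section{Cutting the Brownian Trace} \label{sec-cut}

The gates also give information about a single field or a single path. Call a
set \emph{brittle} if it is the union of a dust and a set of Hausdorff
dimension zero.

\begin{theorem} \label{thm-brittle}
If $h$ is a GFF in $\D$, then $\B(h)$ is almost surely brittle. If $W$ is a
Brownian motion in dimension two or three, then $W[0,\infty)$ is almost
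surely brittle.
\end{theorem}

For a subset $X$ of Euclidean space that contains a continuum, the
topological Hausdorff dimension is the minimum of $1+\dim_H Z$ over all
$Z\subset X$ such that $X\setminus Z$ has topological dimension at most zero
\cite{BBE}. This gives the answer to the second question of
Section~\ref{sec-questions}.

\begin{corollary} \label{cor-path}
In dimensions two and three, $W[0,1]$ and $W[0,\infty)$ almost surely have
topological Hausdorff dimension one. In dimension two, with probability one,
any two points outside $W[0,1]$ are joined by a path that meets $W[0,1]$ in a
set of Hausdorff dimension zero.
\end{corollary}

\noindent{\bf Remark} \, Werner's problem asks for a finite set in the last
statement. We do not prove this.

\section{Applications to Loop Soups and Fractal Percolation} \label{sec-appl}

Consider the Brownian loop soup of \cite{LW} in $\D$, with its intensity
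$c>0$ normalized as in \cite{SW}. Sheffield and Werner \cite{SW} showed that
for $c>1$ the loops form a single, dense cluster. For $c\leq1$ there are
infinitely many clusters, and their closures lie in $\D$.
Theorem~\ref{thm-fields} applies to these closures, although they are much
larger than single paths.

\begin{corollary} \label{cor-soup}
Take two independent loop soups in $\D$ with intensities $c$ and $c'$. Let
$X$ be the set of points that lie in the closure of a cluster of each soup.
Almost surely, $X$ is totally disconnected if and only if $\max(c,c')\leq1$.
\end{corollary}

The critical fractals of \cite{BC} contain continua, but lose all of them
after any increase of the intensity. The Brownian trace is critical in a
similar sense.

\begin{corollary} \label{cor-fractal}
Let $V$ be the limit set of planar Mandelbrot percolation with any retention
probability $p<1$, or the complement of a full plane scale invariant soup in
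the sense of \cite{BC} with any positive intensity. If $W$ is an independent
planar Brownian motion, then $V\cap W[0,\infty)$ is almost surely totally
disconnected.
\end{corollary}

\section{Proofs} \label{sec-proofs}

\subsection{Proofs of the Main Results}

We begin with the known facts about level sets on which the proof rests. All
probability spaces are taken to be standard and complete.

Let $h$ be a GFF in a Jordan domain $D\subset\D$. A \emph{decomposition} of
$h$ is a countable family of disjoint Jordan domains $O\subset D$, called
\emph{cells}, with real labels $\ell(O)$. The cells and labels are measurable
functions of $h$, and
\begin{equation} \label{eq-decomp}
h=\sum_O\ell(O)1_O+h^\Omega \quad\text{in } D,
\end{equation}
where, given the cells and labels, $h^\Omega$ is a GFF in the union $\Omega$
of the cells. Thus the restrictions $h^O$ of $h^\Omega$ to the cells are
conditionally independent GFFs.

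We use two decompositions, given by the two-valued local sets of
\cite{ASW,AS}. In our normalization, the height gap of \cite{SS} equals $\pi$.
\begin{itemize}
\item The \emph{loop decomposition} has labels $\pm\pi$. Its cells have
disjoint closures, contained in $D$. This is the coupling of the GFF with
${\rm CLE}_4$ discovered by Miller and Sheffield.
\item For $0<\eps<1$, the \emph{$\eps$-arc decomposition} has \emph{low}
cells, with label $-\eps\pi$, and \emph{high} cells, with label
$(1-\eps)\pi$. Its construction is recalled in the proof of
Lemma~\ref{lemma-arc}.
\end{itemize}
Both are conformally invariant. In both, each fixed point of $D$ almost
surely lies in a cell, and only finitely many cells have diameter above any
given positive number (see \cite{SW,AS,ALS2} for this last property).

Now let $h$ be a GFF in $\D$ and fix $\eps\in(0,1/8)$. The \emph{domains of
generation $0$} are the cells of the loop decomposition of $h$. If $O$ is a
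domain of generation $k$, the low cells of the $\eps$-arc decomposition of
$h^O$ are domains of generation $k+1$. In a domain $O$ of generation $k$ we
then have
\begin{equation} \label{eq-level}
h=v(O)+h^O,\qquad v(O)=\pm\pi-k\eps\pi.
\end{equation}
A \emph{gate} of $O$ is a point of $\partial O\cap\partial U$, where $U$ is a
high cell of the $\eps$-arc decomposition of $h^O$. Let $Z_\eps(h)\subset\D$
be the set of the gates of all domains of all generations. We say that a
continuum \emph{crosses} an open set if it meets both the set and its
complement.

If $g\in C_c^\infty(\D)$, the laws of $h+g$ and $h$ are equivalent, by the
Cameron--Martin theorem. All these objects are therefore defined for $h+g$
too, and have the same almost sure properties.

We first derive Theorem~\ref{thm-fields} from three lemmas, whose proofs come
afterwards.

\bigskip

\noindent{\bf Proof of Theorem~\ref{thm-fields}} \, In the three lemmas, $h$
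is a GFF in $\D$. The first one provides a domain to start from.

\begin{lemma} \label{lemma-shell}
There is a countable set ${\cal G}\subset C_c^\infty(\D)$ such that, with
probability one, every continuum in $\D$ crosses a cell of the loop
decomposition of $h+g$ for some $g\in{\cal G}$.
\end{lemma}

The second one contains the continuity statement. It is essential that its
constant does not depend on $\eps$.

\begin{lemma} \label{lemma-gates}
There is an absolute constant $C_*$ such that, for every $\eps\in(0,1/8)$,
the following hold with probability one.
\begin{itemize}
\item[(i)] $\dim_P Z_\eps(h)\leq8\eps$.
\item[(ii)] $m^+(h,z)\leq C_*$ for all $z\in Z_\eps(h)$.
\item[(iii)] If a continuum $K\subset\D$ crosses a cell of the loop
decomposition of $h$, and $\sup_{z\in K}m^-(h,z)<\infty$, then $K$ meets
$Z_\eps(h)$.
\end{itemize}
\end{lemma}

The third one is the gap.

\begin{lemma} \label{lemma-gap}
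For every $M>0$ there is $\delta(M)>0$ with the following property. If
$S\subset\D$ is deterministic and $\dim_P S<\delta(M)$, then almost surely no
$z\in S$ satisfies $m(h,z)\leq M$.
\end{lemma}

For $j\geq1$ and $g\in{\cal G}$, put $M_{j,g}=(C_*+\|g\|_\infty+2j)/\tau$.
Choose $\eps\in(0,1/8)$, depending on $j$ and $g$, with
$8\eps<\delta(M_{j,g})$, and let $S_{j,g}=Z_\eps(\phi+g)$. This set is
determined by $\phi$. We condition on $\phi$ and apply Lemma~\ref{lemma-gap}
to $\psi$, which Lemma~\ref{lemma-gates}(i) allows us to do. Almost surely,
for all $j$ and $g$,
\begin{equation} \label{eq-large}
m(\psi,z)>M_{j,g}\quad\text{for every } z\in S_{j,g}.
\end{equation}

Write $u=\phi+\tau\psi$ and $u'=\phi-\tau\psi$, and suppose that
$\B_j(u)\cap\B_j(u')$ contains a continuum $K$. Since $\phi=(u+u')/2$, we
have $m^-(\phi,\cdot)\leq j$ on $K$. By Lemma~\ref{lemma-shell} and
Lemma~\ref{lemma-gates}(iii), there are $g\in{\cal G}$ and
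$z\in K\cap S_{j,g}$. By Lemma~\ref{lemma-gates}(ii),
$m^+(\phi,z)\leq C_*+\|g\|_\infty$. For every $n$,
\[
\tau|\psi_n(z)|=\phi_n(z)-\min\big(u_n(z),u'_n(z)\big)
\leq\phi_n(z)^++u_n(z)^-+u'_n(z)^-.
\]
Averaging over $n$ gives $m(\psi,z)\leq M_{j,g}$, which contradicts
(\ref{eq-large}).

Each compact set $\B_j(u)\cap\B_j(u')$ is thus totally disconnected, and
their union $\B(u)\cap\B(u')$ is a dust. For the last assertion of the
theorem, take $\tau=1$, $\phi=(h+h')/\sqrt2$ and $\psi=(h-h')/\sqrt2$.
\fbox{} \\

It remains to prove the three lemmas. We start with the two shorter ones.

\bigskip

\noindent{\bf Proof of Lemma~\ref{lemma-shell}} \, In this proof, cells are
those of the loop decomposition. Take a small disc centered on the boundary
of a cell. It meets infinitely many cells. Otherwise, since the union of the
cells is dense, the disc would be covered by finitely many disjoint closures
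of cells, hence by a single one, which is impossible at a boundary point of a
Jordan domain. Only finitely many of these cells have diameter above a given
number, so there are cells of arbitrarily small hyperbolic diameter.

Hence, for each $\eta>0$, some rational point lies with positive probability
in a cell of hyperbolic diameter less than $\eta$. By M\"obius invariance,
the same is true of every point. For all $x\in\D$ and $R>0$ we can therefore
choose $r(x,R)>0$ such that the event
\[
E_{x,R}=\{\text{some cell } O \text{ satisfies }
B(x,r(x,R))\subset O\subset B(x,R)\}
\]
has positive probability.

Write $h=\sum_i\xi_ie_i$, where the $\xi_i$ are independent standard
Gaussians and the $e_i\in C_c^\infty(\D)$ form an orthonormal basis of the
Cameron--Martin space. Let ${\cal G}$ consist of the finite rational
combinations of the $e_i$. Consider the event that $E_{x,R}$ occurs for at
least one of the fields $h+g$, $g\in{\cal G}$. For each $n$, it is invariant
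under rational translations of $(\xi_1,\ldots,\xi_n)$. A measurable subset of
${\mathbb R}^n$ with this invariance is null or has null complement, so the
event is independent of $(\xi_1,\ldots,\xi_n)$. As $n$ is arbitrary, its
probability is zero or one, and so it is one.

For each integer $k\geq1$, countably many of the discs $B(x,r(x,1/k))$ cover
$\D$. Almost surely, then, every point of $\D$ lies in arbitrarily small
cells of the fields $h+g$. Given a continuum $K$, take such a cell around a
point of $K$, with diameter less than that of $K$. \fbox{} \\

To pass from finitely many points to all points, we will use the bound
\begin{equation} \label{eq-lip}
|h_n(z)-h_n(z')|\leq\|h\|_{H^{-1}}\|\rho_{n,z}-\rho_{n,z'}\|_{H^1}
\leq C\|h\|_{H^{-1}}8^n|z-z'|.
\end{equation}
It shows that moving $z$ by at most $16^{-N}$ changes
$N^{-1}\sum_{n\leq N}|h_n(z)|$ by an amount that tends to zero as
$N\to\infty$, uniformly in $z$.

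\bigskip

\noindent{\bf Proof of Lemma~\ref{lemma-gap}} \, Choose an even integer $L$
so large that $b=4(M+1)L$ satisfies $b\leq e^{-2}\sqrt{L^3/6}$, and let
$\delta=\delta(M)=1/(12L)$. By taking countable unions, we may assume that
$S$ lies in a compact subset of $\D$ and has upper box dimension less than
$\delta$.

Fix $z\in S$, and let $\beta(t)$ be the average of $h$ on the circle of
radius $e^{-t}$ around $z$. Once these circles lie in $\D$, the increments of
$\beta$ are those of a standard Brownian motion \cite{DS}. Moreover,
$h_n(z)=\int\beta(t)w(t-n\log2)\,{\rm d}t$ for a fixed probability density
$w$ on $(0,\log2)$. Define
\[
Y_k=\sum_{i=1}^L\big(h_{2kL+L+i}(z)-h_{2kL+i}(z)\big).
\]
For $k$ larger than a constant depending only on $S$, the $Y_k$ are Wiener
integrals over disjoint time intervals. They are therefore independent
centered Gaussians, with a common variance $\sigma^2$. The integrand is at
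least $L/2$ on an interval of length $L\log2$, so $\sigma^2\geq L^3/6$.
Bounding the Gaussian density by its maximum gives
$E\,e^{-|Y_k|/b}\leq b/\sigma\leq e^{-2}$.

Let $N=4JL$, with $J$ a large integer. By Markov's inequality,
\[
P\Big(\sum_{n=1}^N|h_n(z)|\leq(M+1)N\Big)
\leq P\Big(\sum_{k=J}^{2J-1}|Y_k|\leq bJ\Big)
\leq e^Je^{-2J}=e^{-N/(4L)}.
\]
For large $N$, the set $S$ has a $16^{-N}$-dense subset with at most
$16^{\delta N}$ points. Since $\delta\log16<1/(4L)$, the Borel--Cantelli
lemma shows that, for all large $J$, the event on the left occurs at none of
these points. By (\ref{eq-lip}), $m(h,z)\geq M+1$ for all $z\in S$.
\fbox{} \\

The proof of Lemma~\ref{lemma-gates} needs two preparations. The first bounds
the field at points outside the cells. It is a quantitative relative of the
absence of thick points on local sets used in \cite{APP}.

\begin{lemma} \label{lemma-bound}
There is an absolute constant $C_0$ with the following property. Let
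$\Omega\subset\D$ be an open set with simply connected components, and let
$h$ be a GFF in $\Omega$. Almost surely, $m(h,z)\leq C_0$ for all
$z\in\D\setminus\Omega$.
\end{lemma}

\noindent{\bf Proof} \, Fix $z\in\D\setminus\Omega$ and distinct points $x,y$
in the same component of $\Omega$, and put $t=|x-y|/|x-z|$. By Koebe's
theorem, the hyperbolic metric of the component has density at least
$1/(2|w-z|)$ at $w$. The hyperbolic distance $d$ between $x$ and $y$ is thus
at least $\frac12\log(1+t)$, and
\[
G_\Omega(x,y)=\log\frac{e^d+1}{e^d-1}
\leq\log\frac{\sqrt{1+t}+1}{\sqrt{1+t}-1}
=2\,{\rm arsinh}(t^{-1/2})\leq2\sqrt{\frac{|x-z|}{|x-y|}}.
\]
For points in different components, $G_\Omega$ vanishes. Integrating against
$\rho_{n,z}(x)\rho_{k,z}(y)$, with $n\geq k$, gives
$0\leq E[h_n(z)h_k(z)]\leq C2^{-(n-k)/2}$.

Each of the $2^N$ sums $\sum_{n\leq N}\pm h_n(z)$ is therefore a centered
Gaussian of variance at most $C'N$, with $C'$ absolute. Hence
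\[
P\Big(\sum_{n=1}^N|h_n(z)|>C_0N\Big)\leq2^Ne^{-C_0^2N/(2C')}.
\]
The set $\D\setminus\Omega$ has a $16^{-N}$-dense subset with $O(256^N)$
points. If $C_0^2>2C'\log512$, the Borel--Cantelli lemma and (\ref{eq-lip})
finish the proof. \fbox{} \\

Put $C_1=C_0+\pi$. By (\ref{eq-decomp}) and Lemma~\ref{lemma-bound}, for
either decomposition of a GFF $h$ in a Jordan domain $D\subset\D$, almost
surely
\begin{equation} \label{eq-outside}
m(h,z)\leq C_1\quad\text{for every } z\in D \text{ that lies in no cell.}
\end{equation}
Since cells are open and disjoint, this applies to every point of $D$ on the
boundary of a cell.

The second preparation describes the high cells.

\begin{lemma} \label{lemma-arc}
Let $\eps\in(0,1/8)$. The $\eps$-arc decomposition of a GFF in a Jordan
domain $D\subset\D$ almost surely has the following properties.
\begin{itemize}
\item[(a)] Every point of $D$ lies in a low cell or in the closure of a high
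cell.
\item[(b)] If $U$ is a high cell, every point of $\overline U\cap D$ has a
neighborhood covered by $\overline U$ and the low cells.
\item[(c)] If $U$ is a high cell, then
$\dim_P(\partial U\cap\partial D)\leq8\eps$.
\end{itemize}
\end{lemma}

\noindent{\bf Proof} \, We treat the disc first.

\medskip

\noindent{\bf The Unit Disc} \, The decomposition is constructed in
\cite{ASW,AS} from the level lines of \cite{SS,WW}. These are simple curves
with boundary value $-\eps\pi$ on their left and $(1-\eps)\pi$ on their
right. The first curve, $\eta$, runs from $-i$ to $i$ and is an
${\rm SLE}_4(-2\eps;2\eps-2)$. It touches both sides of the circle, but
almost surely misses any given boundary point other than $\pm i$.

Each component of $\D\setminus\eta$ is a \emph{pocket}: a Jordan domain
bounded by an arc of the circle and by an arc of a curve already drawn,
called its \emph{lid}. In each pocket one draws the level line between the
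two ends of the lid, oriented so that the side facing the lid carries the
same value as the lid. It meets the lid only at its ends. The region between
the two is a cell, labeled by their common value. The other regions are new
pockets, in which the procedure is repeated. When the cell is high, the new
curve is an ${\rm SLE}_4(-2\eps)$ in the pocket, with its force point next to
its starting point, on the side of the circle.

By construction, the boundary of a cell consists of arcs of these curves and
touches the circle. Near a point of $\D$ on one of the curves, one side of
the curve is filled by a single high cell and the other by a single low cell.
This proves (b).

For $z\in\D$, the cells that meet $B(z,(1-|z|)/2)$ have diameter at least
$(1-|z|)/2$, so there are finitely many of them. Since the union of the cells
is dense, $z$ lies in the closure of one. If $z$ is on its boundary, then $z$
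is on a curve, and hence in the closure of a high cell. This proves (a).

For (c) we use an estimate of Miller and Wu \cite{MW}. An
${\rm SLE}_4(\varrho)$ in the upper half-plane, with $-2<\varrho<0$ and force
point $0^+$, comes within distance $r$ of the point $1$ with probability
$r^{(\varrho+2)^2/4+o(1)}$ as $r\to0$. For $\varrho=-2\eps$, the exponent is
$(1-\eps)^2>1-2\eps$. By scaling, a first moment bound and the
Borel--Cantelli lemma, the curve meets each interval $[1/k,k]$ in a set of
upper box dimension at most $2\eps$. The conformal map from the half-plane to
a pocket extends analytically across the open half-line that corresponds to
the circular arc. We obtain:
\begin{itemize}
\item[$(*)$] $\partial U\cap\partial\D$ is a countable union of sets of upper
box dimension at most $2\eps$.
\end{itemize}

More precisely, this proves $(*)$ for each high cell $U$ whose lid touches the
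circle only at its ends. The only possible exceptions have their lid on
$\eta$ and lie to the right of $\eta$. To deal with them, let $p$ be the
probability that a given point $w$ lies in a high cell violating $(*)$. By
M\"obius invariance, $p$ does not depend on $w$. It is at most the
probability that $w$ is to the right of $\eta$, which tends to zero as
$w\to-1$. Thus $p=0$, and $(*)$ holds for all high cells.

\medskip

\noindent{\bf A General Domain} \, A conformal map $f:\D\to D$ extends to a
homeomorphism of the closures, so (a) and (b) carry over. For (c), note that
the law of the decomposition in $\D$ is unchanged by an independent uniform
rotation. By $(*)$, it is enough to prove the following deterministic claim.
If $S\subset\partial\D$ has upper box dimension less than $1/4$, then, for
almost every $\theta$, the map $f$ is H\"older continuous with exponent $1/4$
on $e^{i\theta}S$. Indeed, such a map multiplies upper box dimension by at
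most four.

Let $T_n=\{w\in\D:\dist(w,S)<2^{2-n}\}$. This set is covered by $O(2^{n/4})$
discs of radius $2^{3-n}$ centered on the circle. A given point of $\D$
therefore lies in $e^{i\theta}T_n$ for a set of angles of measure
$O(2^{-3n/4})$. As $\int_\D|f'|^2\leq\pi$, Fubini's theorem gives
\[
\int_0^{2\pi}\Big(\int_{e^{i\theta}T_n}|f'|^2\Big)\,{\rm d}\theta
=O(2^{-3n/4}).
\]
So, for almost every $\theta$, the inner integral is at most $2^{-n/2}$ for
all large $n$. For such $\theta$ and $n$, the mean value inequality on
$B(w,2^{-n-1})$ yields
\[
|f'(w)|\leq2\cdot2^{3n/4}\quad\text{if }
\dist(w,e^{i\theta}S)\leq2^{1-n}\text{ and }|w|\leq1-2^{-n-1}.
\]
Let $\zeta,\zeta'\in e^{i\theta}S$ satisfy $|\zeta-\zeta'|\leq2^{-n}$.
Integrate $f'$ along the three segments joining $\zeta$, $(1-2^{-n})\zeta$,
$(1-2^{-n})\zeta'$ and $\zeta'$. This gives
$|f(\zeta)-f(\zeta')|\leq C\sum_{k\geq n}2^{-k/4}=O(2^{-n/4})$, which proves
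the claim. \fbox{} \\

\noindent{\bf Proof of Lemma~\ref{lemma-gates}} \, There are countably many
domains $O$ of all generations, and each $h^O$ is conditionally a GFF in $O$.
We may therefore assume that (\ref{eq-outside}) and the conclusions of
Lemma~\ref{lemma-arc} hold for $h$ and for all these fields. Part (i) then
follows from Lemma~\ref{lemma-arc}(c).

For (ii), let $z$ be a gate of a domain $O_k$ of generation $k$, with
ancestors $O_0\supset\cdots\supset O_{k-1}$. Put $O_{-1}=\D$, $h^{\D}=h$ and
$v(\D)=0$. Let $i$ be the largest index with $z\in O_i$. Then $i<k$ and
$z\in\partial O_{i+1}$. By (\ref{eq-outside}), $m(h^{O_i},z)\leq C_1$. Since
$v(O_i)\leq\pi$, (\ref{eq-level}) gives (ii) with $C_*=C_1+\pi$.

For (iii), we first show that $K$ crosses domains of only finitely many
generations. Suppose that it crosses a domain $O$ of generation $k$, and
consider the \emph{loop} decomposition of $h^O$. Some $z\in K\cap O$ lies in
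none of its cells. Indeed, if $K$ meets one of these cells, then it also
meets the boundary of that cell, which is contained in $O$. By
(\ref{eq-level}) and (\ref{eq-outside}),
\[
m^-(h,z)\geq-v(O)-m(h^O,z)\geq k\eps\pi-\pi-C_1.
\]
As $m^-(h,\cdot)$ is bounded on $K$, this bounds $k$.

By assumption, $K$ crosses a domain of generation $0$. Let $O$ be a domain of
maximal generation among those crossed by $K$. (Its value $v(O)$ plays the
role of the critical level mentioned in the introduction.) Consider the
$\eps$-arc decomposition of $h^O$. If $K$ met a low cell, it would cross it,
because $K\not\subset O$. This would contradict maximality. So $K$ avoids the
low cells, and by Lemma~\ref{lemma-arc}(a) it meets $\overline U$ for some
high cell $U$.

Suppose that $K$ misses $\partial U\cap\partial O$. Then the nonempty compact
set $K\cap\overline U$ is contained in $O$, and by Lemma~\ref{lemma-arc}(b) it
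is relatively open in $K$. Since $K$ is connected, it equals $K$. This
contradicts $K\not\subset O$. Hence $K$ contains a gate of $O$. \fbox{} \\

The proof of Theorem~\ref{thm-fields} is now complete. To pass to Brownian
motion, we use the \emph{first passage sets} of Aru, Lupu and Sep\'ulveda.
For a GFF $h$ in $\D$ and $a>0$, the first passage set ${\mathbb A}_{-a}$ is a
connected compact subset of $\overline\D$ that contains $\partial\D$ and has
the following two properties.
\begin{itemize}
\item In $\D$ one has $h=\nu-a+h^\Omega$, where $\nu$ is a nonnegative measure
and, given ${\mathbb A}_{-a}$, the field $h^\Omega$ is a GFF in
$\Omega=\D\setminus{\mathbb A}_{-a}$ \cite{ALS1}.
\item Let $\Xi_a$ be a Poisson process whose intensity is $a^2$ times the
(suitably normalized) measure on Brownian excursions in $\D$ from boundary to
boundary. Take an independent loop soup with $c=1$. Let $F_a$ be the closure
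of the union of the excursions and of the loop clusters that they meet. Then
$F_a\cup\partial\D$ has the law of ${\mathbb A}_{-a}$ \cite[Section 5]{ALS2}.
\end{itemize}

\begin{lemma} \label{lemma-embed}
For each $a>0$, the excursions and the loop soup can be coupled with a GFF
$h$ in $\D$ so that $F_a\cap\D\subset\B(h)$ almost surely.
\end{lemma}

\noindent{\bf Proof} \, Couple them so that
$F_a\cup\partial\D={\mathbb A}_{-a}$. The components of $\Omega$ are simply
connected, and $h_n(z)\geq-a+h^\Omega_n(z)$ for $z\in\D$ and $n$ large. By
Lemma~\ref{lemma-bound}, $m^-(h,z)\leq a+C_0$ for all
$z\in{\mathbb A}_{-a}\cap\D$. \fbox{} \\

\noindent{\bf Proof of Theorem~\ref{thm-double}} \, The number of excursions
of $\Xi_1$ that reach the circle $\{|z|=1/2\}$ is Poisson with positive,
finite mean. Condition on there being at least one, and pick one uniformly.
After its first visit to that circle, it is a Brownian motion started
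uniformly on the circle and killed on leaving $\D$.

Apply this to two independent copies of the coupling in
Lemma~\ref{lemma-embed}. We obtain independent Brownian motions $W$ and $W'$
for which, by Theorem~\ref{thm-fields}, almost surely
\begin{equation} \label{eq-arcs}
W[0,s]\cap W'[0,t]\ \text{ is totally disconnected}
\end{equation}
whenever both arcs lie in $\D$.

At time $1$, the killed motions have a positive joint density on $\D^2$. By
the Markov property, the same statement holds for almost every pair of
starting points in $\D^2$. By scaling, we may replace $\D$ by $B(0,k)$ for
every integer $k$. Hence, for almost every pair of starting points in $\C^2$,
(\ref{eq-arcs}) holds almost surely for all $s$ and $t$. By translation
invariance, this is true for every starting point of $W$ and almost every
starting point of $W'$.

Now consider a single Brownian motion and rationals $0<q<r<t$. Given the path
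up to time $q$, the point $W(r)$ has a density. So $W[0,q]\cap W[r,t]$ is
almost surely totally disconnected. The set of double points is the union of
these countably many compact sets, and is therefore a dust.

For two independent motions, the same argument applies to the sets
$W[0,t]\cap W'[r,t]$ with $0<r<t$ rational. Their union is the intersection
of the traces, except possibly for the point $W'(0)$. \fbox{}

\subsection{Proofs of the Results on Cuts}

\noindent{\bf Proof of Theorem~\ref{thm-brittle}} \, For each integer $k>8$,
let $S_k=\bigcup_{g\in{\cal G}}Z_{1/k}(h+g)$. By Lemmas \ref{lemma-shell} and
\ref{lemma-gates}, almost surely $\dim_H S_k\leq8/k$, and $S_k$ meets every
continuum contained in one of the sets $\B_j(h)$.

Choose a $G_\delta$ set $S'_k\supset S_k$ of the same Hausdorff dimension.
Then $\B_j(h)\setminus S'_k$ is a countable union of compact sets and
contains no continuum, so it is a dust. The set $Z=\bigcap_kS'_k$ has
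Hausdorff dimension zero, and
\[
\B(h)\setminus Z=\bigcup_{j,k}\big(\B_j(h)\setminus S'_k\big)
\]
is a dust. Thus $\B(h)$ is brittle.

Brittleness passes to compact subsets, to countable unions and to images
under similarities. By the first paragraph of the proof of
Theorem~\ref{thm-double}, a planar Brownian path stopped at distance $1/4$
from its starting point is almost surely brittle. By scaling, so is the whole
planar trace.

Let $W$ be three-dimensional, and let $\hat W$ consist of its first two
coordinates. Write $\hat W[0,\infty)=Z\cup\bigcup_iY_i$, where $\dim_H Z=0$
and the $Y_i$ are compact and totally disconnected. Kaufman's theorem
\cite{Kau,MP} states that, almost surely, $\dim_H\hat W(T)=2\dim_H T$ for all
sets $T\subset[0,\infty)$ simultaneously. Since $W$ is locally H\"older
continuous, it follows that $W[0,\infty)\cap(S\times{\mathbb R})$ has
Hausdorff dimension zero for every planar set $S$ of Hausdorff dimension
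zero.

We use this with $S=Z$, and also with $S$ a single point. A continuum in the
compact set $W[0,k]\cap(Y_i\times{\mathbb R})$ would project to a single
point. It would then have dimension zero, which is impossible. These compact
sets therefore form a dust, and the rest of the trace lies in
$Z\times{\mathbb R}$ and has dimension zero. \fbox{} \\

\noindent{\bf Proof of Corollary~\ref{cor-path}} \, The first statement
follows from Theorem~\ref{thm-brittle} and the formula quoted before the
corollary.

For the second, write $W[0,1]=Z\cup\bigcup_iY_i$ as above, and let
$x,y\notin W[0,1]$. The continuous paths from $x$ to $y$ form a complete
space under the uniform metric. Those that avoid $Y_i$ form an open subset.
This subset is also dense, because $Y_i$ is nowhere dense and, having
topological dimension at most zero, disconnects no open disc
\cite[Chapter IV]{HW}. By Baire's theorem, some path avoids all the $Y_i$. It
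meets $W[0,1]$ only in $Z$. \fbox{}

\subsection{Proofs Concerning Loop Soups and Fractal Percolation}

\noindent{\bf Proof of Corollary~\ref{cor-soup}} \, If one intensity exceeds
$1$, then $X$ contains every loop of the other soup. Otherwise, by
monotonicity, we may assume that $c=c'=1$.

Give each soup its own independent family of excursion processes, increasing
in $a$, and form the sets $F_a$ and $F'_a$. By Lemma~\ref{lemma-embed} and
Theorem~\ref{thm-fields}, almost surely $F_a\cap F'_a\cap\D$ is a dust for
every positive integer $a$. The excursions that hit a given loop have
positive measure. So the closure of each cluster is contained in $F_a$,
respectively $F'_a$, for all large $a$. Hence $X$ is contained in a countable
union of dusts. \fbox{} \\

\noindent{\bf Proof of Corollary~\ref{cor-fractal}} \, In both cases there
are $C,\gamma>0$ such that
\[
P\big(V\cap B(z,r)\neq\emptyset\big)\leq Cr^\gamma
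\quad\text{for all } z\in\C \text{ and } r>0.
\]
For Mandelbrot percolation this holds because a square of level $n$ survives
with probability $p^n$. For a soup, recall that its sets have nonempty
interior, and take the cutoff to be $1$. There are $r_0,q>0$ such that
$B(0,r_0)$ is covered by a set of diameter in $(1/2,1]$ with probability at
least $q$. By scale and translation invariance, each $k\geq0$ with
$2^{-k}r_0\geq r$ gives an independent chance, at least $q$, that $B(z,r)$ is
covered by a set of diameter in $(2^{-k-1},2^{-k}]$.

Summing the displayed bound over covers shows that $V$ almost surely misses
any given set of Hausdorff dimension zero. Condition on $W$ and apply
Theorem~\ref{thm-brittle}. Then $V\cap W[0,\infty)$ is almost surely
contained in a dust. \fbox{}

\begin{thebibliography}{99}

\bibitem{AGS} J. Aru, C. Garban and A. Sep\'ulveda, Percolation for 2D
classical Heisenberg model and exit sets of vector valued GFF,
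arXiv:2212.06767.

\bibitem{ALS1} J. Aru, T. Lupu and A. Sep\'ulveda, First passage sets of the
2D continuum Gaussian free field, \emph{Probab. Theory Related Fields}
{\bf 176} (2020).

\bibitem{ALS2} J. Aru, T. Lupu and A. Sep\'ulveda, The first passage sets of
the 2D Gaussian free field: convergence and isomorphisms, \emph{Comm. Math.
Phys.} {\bf 375} (2020).

\bibitem{APP} J. Aru, L. Papon and E. Powell, Thick points of the planar GFF
are totally disconnected for all $\gamma\neq0$, \emph{Electron. J. Probab.}
{\bf 28} (2023).

\bibitem{AS} J. Aru and A. Sep\'ulveda, Two-valued local sets of the 2D
Gaussian free field: connectivity, labels, and induced metrics,
\emph{Electron. J. Probab.} {\bf 23} (2018).

\bibitem{ASW} J. Aru, A. Sep\'ulveda and W. Werner, On bounded-type thin
local sets of the two-dimensional Gaussian free field, \emph{J. Inst. Math.
Jussieu} {\bf 18} (2019).

\bibitem{BBE} R. Balka, Z. Buczolich and M. Elekes, A new fractal dimension:
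the topological Hausdorff dimension, \emph{Adv. Math.} {\bf 274} (2015).

\bibitem{BC} E. I. Broman and F. Camia, Universal behavior of connectivity
properties in fractal percolation models, \emph{Electron. J. Probab.}
{\bf 15} (2010).

\bibitem{Bur} K. Burdzy, Cut points on Brownian paths, \emph{Ann. Probab.}
{\bf 17} (1989).

\bibitem{CCD} J. T. Chayes, L. Chayes and R. Durrett, Connectivity properties
of Mandelbrot's percolation process, \emph{Probab. Theory Related Fields}
{\bf 77} (1988).

\bibitem{DS} B. Duplantier and S. Sheffield, Liouville quantum gravity and
KPZ, \emph{Invent. Math.} {\bf 185} (2011).

\bibitem{HW} W. Hurewicz and H. Wallman, \emph{Dimension Theory}, Princeton
University Press (1941).

\bibitem{Kau} R. Kaufman, Une propri\'et\'e m\'etrique du mouvement brownien,
\emph{C. R. Acad. Sci. Paris} {\bf 268} (1969).

\bibitem{LW} G. F. Lawler and W. Werner, The Brownian loop soup,
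\emph{Probab. Theory Related Fields} {\bf 128} (2004).

\bibitem{MW} J. Miller and H. Wu, Intersections of SLE paths: the double and
cut point dimension of SLE, \emph{Probab. Theory Related Fields} {\bf 167}
(2017).

\bibitem{MP} P. M\"orters and Y. Peres, \emph{Brownian Motion}, Cambridge
University Press (2010).

\bibitem{Pem} R. Pemantle, The probability that Brownian motion almost
contains a line, \emph{Ann. Inst. H. Poincar\'e Probab. Statist.} {\bf 33}
(1997).

\bibitem{SS} O. Schramm and S. Sheffield, A contour line of the continuum
Gaussian free field, \emph{Probab. Theory Related Fields} {\bf 157} (2013).

\bibitem{SW} S. Sheffield and W. Werner, Conformal loop ensembles: the
Markovian characterization and the loop-soup construction, \emph{Ann. of
Math.} {\bf 176} (2012).

\bibitem{WW} M. Wang and H. Wu, Level lines of Gaussian free field I:
zero-boundary GFF, \emph{Stochastic Process. Appl.} {\bf 127} (2017).

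\end{thebibliography}

\end{document}
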